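# Counting multilinear monomials in time $n^{o(k)}$, and faster detection over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arvind, Chatterjee, Datta and Mukhopadhyay sum the coefficients of the degree-$k$ multilinear monomials of a polynomial-size circuit in time $n^{k/2+O(\log k)}$. They detect such a monomial in time $O^*(4.32^k)$. Pratt improved these bounds to $O^*(n^{k/2})$ and $O^*(4.075^k)$. We solve the counting problem deterministically in time $n^{O(k\sqrt{\log\log k/\log k})}$ and polynomial space, over every commutative ring. Over every field, we solve detection in randomized time $O^*(2.6^k)$, or in time $O^*(3.39^k)$ with polynomial space.

## 1. Results

Let $R$ be a commutative ring. Let $f\in R[x_1,\dots,x_n]$ be given by an arithmetic circuit with $s$ gates of fan-in two, where $k\le n\le s$. Cancellations are allowed.

- **Counting**, or $(k,n)$-MLC: compute the sum of the coefficients of the degree-$k$ multilinear monomials of $f$.
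- **Detection**, or $k$-MMD: decide whether one of these coefficients is nonzero.

Time counts bit operations and ring operations. Space counts bits and ring elements. The notation $O^*$ hides a polynomial in $s$, and $\log$ has base two.

### Previous work

**Counting.** Koutis and Williams [KW] obtained time $O^*(n^{k/2})$ modulo two. Arvind et al. [ACDM] obtained $n^{k/2+O(\log k)}$ over every field. In characteristic zero, Pratt [Pra] used $\binom n{\le k/2}$ evaluations of $f$ and showed that this is essentially optimal for black-box algorithms. Smaller linear exponents are known for particular packing and subgraph problems [BKK, CDM]. I know of no better bound stated for general circuits.

**Detection.** Time $O^*(2^k)$ is known for monotone circuits and in characteristic two [KW, EKW]. For general circuits, the bound $O^*(4.32^k)$ is due to Brand, Dell and Husfeldt [BDH], and in polynomial space to [ACDM]. Pratt improved it to $O^*(4.075^k)$ in polynomial space. For skew circuits, the method of Brand and Pratt [BP] gives $O^*(2.619^k)$ in exponential space. Deterministic time $O^*(2^{o(k)})$ would imply $\mathrm{FPT}=\mathrm W[1]$ [KK].

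**Tensor contraction.** The 2026 refutations of the Exponential Time Hypothesis by OpenAI [Ope] and Anthropic [Ant] rest on subexponential contraction of tensor networks. Theorem D.1 of [Ope] contracts a bipartite network with $O(N)$ Boolean wires and maximum degree $N^{9/10}$ in time $2^{O(N/\sqrt{\log N})}$. The approach of [Ant] goes through complete-graph networks with large edge domains; see [Maj].

### What is new

Put $\eta(m)=\sqrt{\log\log m/\log m}$.

**Theorem 1.** Let $m$ be a power of two with $16\le m\le k^{1/4}$. Over every commutative ring, counting can be solved deterministically in polynomial space and time
$$s^{O(m)}\,(mn/k)^{O(k\,\eta(m))}.$$
In particular:

1. If $s=n^{O(1)}$ and $k\ge16$, time $n^{O(k\,\eta(k))}=n^{o(k)}$ suffices.
2. For every $\varepsilon>0$ there is a constant $C$ such that time $O\big(\binom nk^{\varepsilon}s^C\big)$ suffices whenever $k\le n/C$.

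**Theorem 2.** Over every fixed field, detection has randomized algorithms with one-sided error that use

- **(a)** time $O^*((3\sqrt3/2+\varepsilon)^k)$ for any fixed $\varepsilon>0$, and hence time $O^*(2.6^k)$;
- **(b)** time $O^*(3.39^k)$ and polynomial space.

| General circuits | [ACDM] | Best previous [Pra] | Here |
|---|---|---|---|
| Counting | $n^{k/2+O(\log k)}$ | $n^{k/2}$ | $n^{o(k)}$ |
| Detection | $4.32^k$ | $4.075^k$ | $2.6^k$ |
| Detection, polynomial space | $4.32^k$ | $4.075^k$ | $3.39^k$ |

Theorem 2 is an improvement in every characteristic other than two. The constants in both theorems are large, and I claim no gain for small $k$.

Theorem 1 combines a reduction to tensor contraction (Section 4) with a contraction algorithm (Section 3). The discovery that contraction is subexponential belongs to [Ope, Ant], and my exponent is larger than theirs by a $\sqrt{\log\log}$ factor. I give a complete proof because the application needs a fixed number of vertices, arbitrary rings and polynomial space together. Neither theorem depends on those manuscripts. The only non-elementary result used is a theorem of [CJN], needed for Theorem 2(b).

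## 2. Splitting a circuit

Both theorems use the following standard form of depth reduction [Hya, AV].

**Lemma 3.** Let $1\le m\le k$. The degree-$k$ part of $f$ is a sum of $s^{O(m)}$ products $g_1\cdots g_m$. Each $g_u$ is homogeneous of degree $d_u\le 3k/m$ and has a circuit of size $s^{O(1)}$, and $\sum_u d_u=k$. The products can be listed in time $s^{O(m)}$ and polynomial space.

*Proof.* Homogenize the circuit, obtaining size $O(sk^2)$.

Consider any homogeneous circuit of size $\sigma$ and degree $d\ge2$. Walk down from the output, always moving to a child of largest degree. The first gate of degree at most $2d/3$ has degree greater than $d/3$. Let $g$ be its polynomial.

For a gate computing $p$, let $p'$ be its value when the chosen gate is replaced by zero. Then $p=p'+gh_p$. Here $h=1$ at the chosen gate, $h=0$ at gates that do not depend on it, and elsewhere
$$h_{p+q}=h_p+h_q,\qquad h_{pq}=h_pq+p'h_q.$$
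So $h$ at the output has a homogeneous circuit of size $O(\sigma)$. Remove the zeroed gate, simplify, and repeat. This writes the output as a sum of at most $\sigma$ products of two factors. Each factor has degree in $[d/3,2d/3]$ and size $O(\sigma)$.

Apply this step repeatedly to every factor of degree greater than $3k/m$. Every factor created has degree greater than $k/m$, so a product has at most $m$ factors. Pad it with ones. The splits are nested to depth $O(\log m)$, so sizes remain polynomial. Depth-first enumeration uses polynomial space. ∎

## 3. Contracting networks with large domains

A *network* is a simple graph in which each edge $e$ has a finite domain $\Omega_e$. Each vertex $u$ has a table $F_u:\prod_{e\ni u}\Omega_e\to R$. The *value* $Z$ is the sum, over all assignments to the edges, of the product of the tables. The *load* of $u$ is $\sum_{e\ni u}\log|\Omega_e|$.

**Proposition 4.** Let $m=2^K\ge16$. The value of a network with $m$ vertices and loads at most $B$ can be computed deterministically with $2^{O(mB\,\eta(m)+m^3)}$ operations and table queries, in space $\mathrm{poly}(m,B)$.

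We place the vertices on a $K$-dimensional cube. We then write $Z$ as a sum of terms, each of which nearly factors across some coordinate cut. Different terms use different cuts.

### 3.1 A uniform network

Write each edge value as a string of digits from $[K]$. Set table entries to zero on unused strings. Each vertex sees at most $B/\log K+m$ digits.

Add $m$ relay vertices, and distribute the digits of each edge among them as evenly as possible. Replace each digit by two copies, which join the two endpoints to its relay. The table $H_v$ of relay $v$ is $1$ if all its pairs of copies agree, and $0$ otherwise.

An original vertex and a relay now share at most $B/(m\log K)+m+1$ digits. Pad with digits forced to a fixed value, so that every such pair shares exactly $t$ digits. We take $t\ge m$ even, with $t=O(B/(m\log K)+m)$.

Index both sides by $G=\mathbb F_2^K$. Then
$$Z=\sum_{(x_{uv})}\ \prod_{u\in G}F_u\big((x_{uv})_v\big)\prod_{v\in G}H_v\big((x_{uv})_u\big),\qquad x_{uv}\in[K]^t.$$
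Put $N=m^2t\log K=O(mB+m^3\log K)$. Since $\eta(m)\log K=O(1)$, it suffices to achieve time $2^{O(N\eta(m))}$.

### 3.2 Encoding in an exterior algebra

Let $C=[t]\times[K]$. A *mode* is a triple $(u,g,c)\in G\times G\times C$. We call $u$ its *site* and $g$ its *class*.

Take the exterior algebra with one generator $e_x$ for each mode $x$. Give it the bilinear form $\langle\cdot,\cdot\rangle$ in which ordered monomials are orthonormal. Let $\epsilon_x$ be left multiplication by $e_x$, and let $\partial_x$ be its adjoint. These operators anticommute when they belong to different modes.

For $w\in[K]^t$ put
$$E(u,g,w)=\bigwedge_{l=1}^t e_{(u,g,(l,w_l))}.$$
These elements commute because $t$ is even. Define
$$a_u=\sum_{(x_{uv})_v}F_u\big((x_{uv})_v\big)\bigwedge_v E(u,u+v,x_{uv}),$$
$$b_v=\sum_{(x_{uv})_u}H_v\big((x_{uv})_u\big)\bigwedge_u E(v,u+v,x_{uv}).$$
Each of these involves modes at a single site.

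Let $Y_i$ be the involution on modes that flips bit $i$ of the site when $g_i=1$, and does nothing when $g_i=0$. Let $T_i$ be the induced algebra automorphism. The product $T_1\cdots T_K$ sends $E(u,u+v,w)$ to $E(v,u+v,w)$. Hence
$$Z=\Big\langle \bigwedge_v b_v,\ T_1\cdots T_K\bigwedge_u a_u\Big\rangle.\tag{1}$$

Now let $Q\subseteq G$ be a subcube with free coordinate set $I$, and put $j=|I|$. Work with the modes whose sites lie in $Q$. For $i\in I$ and each two-cycle $\{x,y\}$ of $Y_i$, define
$$L_{xy}=(\epsilon_x-\epsilon_y)(\partial_x-\partial_y).$$
For fixed $i$ these are even operators on disjoint modes, so they commute. Let $D_{i,r}$ be their $r$-th elementary symmetric polynomial.

All these operators have integer matrices. An identity between them with integer coefficients can therefore be checked over $\mathbb Q$, and it then holds over $R$.

Over $\mathbb Q$, replace each pair $e_x,e_y$ by $e_x+e_y$ and $e_x-e_y$. On monomials in the new generators, $L_{xy}/2$ is the indicator that $e_x-e_y$ occurs. Thus $J_i=\frac12\sum L_{xy}$ counts the factors in the $(-1)$-eigenspace of $Y_i$. It follows that
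$$D_{i,r}=2^r\binom{J_i}{r},\qquad T_i=(-1)^{J_i}=\sum_r(-1)^rD_{i,r}.\tag{2}$$

The maps $Y_i$, $i\in I$, have the common eigenbasis
$$\hat e_{\chi,g,c}=\sum_{u\in Q}\Big(\prod_{i\in I}\chi_i^{u_i}\Big)e_{(u,g,c)},\qquad \chi\in\{\pm1\}^I.$$
On a monomial in these vectors, $J_i$ counts the factors with $g_i=1$ and $\chi_i=-1$. In particular, all the $D_{i,r}$ commute. For $\mathbf r=(r_i)_{i\in I}$, write $D_{\mathbf r}=\prod_iD_{i,r_i}$.

Let $W_Q$ be the span of the monomials with exactly $2^jt$ factors from each class. These monomials have degree
$$P_j=2^jmt.$$
The element $b_Q=\bigwedge_{v\in Q}b_v$ lies in $W_Q$, and every $D_{\mathbf r}$ preserves the number of factors in each class. So $\langle b_Q,D_{\mathbf r}a\rangle$ depends only on the restriction of $D_{\mathbf r}$ to $W_Q$. This restriction is zero if some $r_i>P_j$.

### 3.3 Some coordinate is nearly balanced

For $j\ge1$ put $\rho_j=P_j\sqrt{\ln K/(2j)}$. The next lemma is an instance of the level-one inequality of Boolean Fourier analysis.

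**Lemma 5.** Every joint eigenvalue of $(J_i)_{i\in I}$ on $W_Q$ satisfies $|J_i-P_j/4|\le\rho_j$ for some $i$.

*Proof.* Take a monomial of $W_Q$ in the vectors $\hat e$. Its factors of class $g$ form a subset $S_g\subseteq\{\pm1\}^I\times C$ of density $1/K$. Let $\mu_{g,i}$ be the average of $\chi_i$ over $S_g$.

Choose signs $\sigma_i$ with $\sigma_i\mu_{g,i}=|\mu_{g,i}|$. For $\theta>0$, Jensen's inequality gives
$$e^{\theta\sum_i|\mu_{g,i}|}\le\mathbb E_{S_g}\,e^{\theta\sum_i\sigma_i\chi_i}\le K(\cosh\theta)^j\le Ke^{j\theta^2/2}.$$
Taking $\theta=\sqrt{2\ln K/j}$ yields $\sum_i|\mu_{g,i}|\le\sqrt{2j\ln K}$.

Half of the classes have $g_i=1$, so
$$J_i=\frac{P_j}{4}-\frac{2^jt}{2}\sum_{g:\,g_i=1}\mu_{g,i}.$$
Therefore $\sum_i|J_i-P_j/4|\le\frac12P_j\sqrt{2j\ln K}=j\rho_j$. ∎

Let $q,q+1,\dots,q+d$ be the integers in $[0,P_j]$ within distance $\rho_j$ of $P_j/4$. Then $d\le2\rho_j$. We interpolate on this window, as Alman and Williams [AW] do to prove that Hadamard matrices are not rigid.

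**Lemma 6.** For every $\mathbf r\in\{0,\dots,P_j\}^I$, we have on $W_Q$
$$D_{\mathbf r}=\sum_{\substack{\mathbf r'\in\{0,\dots,P_j\}^I\\ \min_i r'_i\le d}}c(\mathbf r,\mathbf r')\,D_{\mathbf r'}.$$
Each coefficient is an integer computable in time $\mathrm{poly}(N)$.

*Proof.* Put $p_r(J)=2^r\binom Jr$. Vandermonde's identity gives
$$\binom Jr=\sum_{h=0}^r\binom q{r-h}\binom{J-q}{h},\qquad \binom{J-q}{h}=\sum_{l=0}^h\binom{-q}{h-l}\binom Jl.$$
The terms with $h>d$ vanish on the window. So on the window $p_r$ agrees with $\tilde p_r=\sum_l\pi(r,l)p_l$, where
$$\pi(r,l)=2^{r-l}\sum_{h=l}^{\min(d,r)}\binom q{r-h}\binom{-q}{h-l}.$$
This number is an integer, and it is zero for $l>\min(d,r)$.

By Lemma 5, $\prod_i(p_{r_i}-\tilde p_{r_i})(J_i)=0$ on $W_Q$. Subtract this product from $D_{\mathbf r}$ and expand. The coefficient of $D_{\mathbf r'}$ is
$$c(\mathbf r,\mathbf r')=\prod_i\delta_{r_i,r'_i}-\prod_i\big(\delta_{r_i,r'_i}-\pi(r_i,r'_i)\big).$$
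It vanishes when every $r'_i$ exceeds $d$. ∎

### 3.4 The recursion

A *call* on $Q$ computes
$$\Big\langle b_Q,\ D_{\mathbf r}\bigwedge_{u\in Q}w_ua_u\Big\rangle.\tag{3}$$
Here $w_u$ is a word in the operators $\epsilon_x,\partial_x$ at site $u$, and the sites are taken in a fixed order. By (1) and (2), $Z$ is a signed sum of $(P_K+1)^K$ calls on $G$.

If $j=0$, enumerate the $K^{mt}$ monomials of $a_u$. The word $w_u$ sends each to zero or to a signed monomial. Its contribution to (3) takes at most two table queries.

If $j\ge1$, proceed as follows.

1. Apply Lemma 6. For each term $\mathbf r'$, choose $i$ with $r'_i\le d$. Split $Q$ along coordinate $i$ into $Q_0$ and $Q_1$.

2. There are $KP_j$ modes in $Q$. Expand $D_{i,r'_i}$ into at most $\binom{KP_j}{r'_i}4^{r'_i}$ signed words. Each word turns the wedge in (3) into $\pm A_0\wedge A_1$, where $A_\nu=\bigwedge_{u\in Q_\nu}w'_ua_u$ for new words $w'_u$. The sign is computable because each $w_ua_u$ is homogeneous of known degree.

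3. For $l\ne i$, every two-cycle of $Y_l$ lies within one half. Hence
$$D_{l,r}=\sum_{h=0}^r D^{Q_0}_{l,h}D^{Q_1}_{l,r-h}.$$
Expand all the remaining factors in this way.

The operators in step 3 are even, so they act on their own halves without signs. Also $b_Q=b_{Q_0}\wedge b_{Q_1}$. Every resulting term is therefore an integer times a product of two calls,
$$\langle b_{Q_0},D_{\mathbf h}A_0\rangle\,\langle b_{Q_1},D_{\mathbf h'}A_1\rangle.$$
Discard the terms with an index above $P_{j-1}$, which are zero. Evaluate the others recursively.

A call of dimension $j$ makes at most
$$2(P_j+1)^{2j}\left(\frac{4eKP_j}{2\rho_j}\right)^{2\rho_j}=2(P_j+1)^{2j}\,2^{O(\rho_j\log K)}$$
recursive calls. Here we used $2\rho_j\le KP_j$ and $P_j/(2\rho_j)\le\sqrt K$. Since $P_j$ grows geometrically,
$$\sum_{j=1}^K\rho_j\log K=O\Big(P_K\log K\sqrt{\log K/K}\Big)=O(N\eta(m)).$$

The other factors in the running time are $(P_K+1)^{O(K^2)}$ and $K^{mt}=2^{N/m}$. Both are $2^{O(N\eta(m))}$, because $P_K\ge m^3=8^K$ and $1/m\le\eta(m)$.

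The recursion has depth $K$, and all sums are enumerated term by term. So the space is $\mathrm{poly}(N)$. This proves Proposition 4. ∎

## 4. Counting: proof of Theorem 1

By Lemma 3, it suffices to treat one product $g_1\cdots g_m$. For a set $A$ of size $d_u$, let $g_u[A]$ be the coefficient of $\prod_{i\in A}x_i$ in $g_u$. We must compute
$$\sum_{\substack{A_1,\dots,A_m\text{ pairwise disjoint}\\|A_u|=d_u}}\ \prod_u g_u[A_u].\tag{4}$$
Since $g_u$ is homogeneous of degree $|A|$, inclusion–exclusion gives
$$g_u[A]=\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}g_u(\mathbf 1_{A'}).$$
So one coefficient costs time $O^*(2^{3k/m})$ and polynomial space.

Fix $k_1,\dots,k_m\in\{\lfloor k/m\rfloor,\lceil k/m\rceil\}$ with sum $k$. A tuple in (4) with union $S$ uniquely determines two objects:

- a partition of $[n]$ into consecutive intervals $U_1,\dots,U_m$ such that $|S\cap U_v|=k_v$ for all $v$, and $\max U_v\in S$ for $v<m$;
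- the matrix $k_{uv}=|A_u\cap U_v|$, which has row sums $d_u$ and column sums $k_v$.

Enumerate all interval partitions with $|U_v|\ge k_v$ and all nonnegative integer matrices with these sums. There are at most $n^m(k+1)^{m^2}$ choices. For each choice, build a network on the complete bipartite graph with $m$ rows and $m$ columns:

- Edge $(u,v)$ carries a $k_{uv}$-element subset $A_{uv}\subseteq U_v$, represented by its lexicographic rank.
- Row $u$ has table $g_u[\bigcup_vA_{uv}]$.
- Column $v$ has table $1$ if its sets are pairwise disjoint and, when $v<m$, one of them contains $\max U_v$. Otherwise its table is $0$.

The value of this network is exactly the part of (4) belonging to that choice.

A row has at most $\binom n{d_u}$ assignments, and a column has at most $\binom{mn}{k_v}$. Since $d_u,k_v\le3k/m$, every load is at most
$$B=\frac{3k}{m}\log\frac{m^2n}{k}.$$
Proposition 4, applied with $2m$ vertices, evaluates the network with
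$$(mn/k)^{O(k\eta(m))}\,2^{O(m^3)}$$
operations and queries.

Because $m\le k^{1/4}$, the quantities $m^3$ and $m^2\log(k+1)$ are $O(k/m)$. Also $k/m\le k\eta(m)$. So the enumeration and the cost of the queries are absorbed in the stated bound. Every step uses polynomial space.

For statement 1, take the largest admissible $m$. For statement 2, take $m$ to be a large constant and $C\ge m$. Then $mn/k\le(n/k)^2$, and $(n/k)^k\le\binom nk$. In both cases, the bounded values of $k$ with no suitable $m$ are handled by brute force. ∎

For example, the usual generating circuits now count copies of a $k$-vertex tree in time $n^{o(k)}$. They also count packings of $k$ sets of size $p$ from a polynomial-size family in time $n^{o(pk)}$.

**Remark.** Better contraction bounds transfer through this reduction. Suppose $s=n^{O(1)}$, $k\ge\log n$, and $R=\mathbb Z/2^P\mathbb Z$ with $P=O(k\log n)$. Take $m=\Theta(k^{1/4})$ and write the edge values in binary. With $N=k\log n$, the networks have $O(N)$ wires and degree $O(N^{7/8})$. Theorem D.1 of [Ope], in the form quoted in [ELSX, §3.4], then gives time $n^{O(k/\sqrt{\log k})}$.

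## 5. Detection: proof of Theorem 2

Replace $f$ by its degree-$k$ part. Multiplying by a bounded number of fresh variables lets us assume that $k$ is divisible by any chosen constant. We pass to a field extension of degree $O(\log k)$ when necessary.

### 5.1 Block sieves

Fix $\ell$, and put $y(z)=\sum_{i=0}^{2\ell-2}z^iy_i$. Call a linear functional $\psi$ on $\mathbb F[y_0,\dots,y_{2\ell-2}]$ a *sieve for* $\mathcal L\subseteq\mathbb N$ if the polynomial
$$\psi\big(y(z_1)\cdots y(z_j)\big)$$
has two properties. For every $j$, it vanishes when two of the $z_i$ are identified. For $j\in\mathcal L$, it is nonzero.

Take $b$ disjoint copies $y^{(1)},\dots,y^{(b)}$ of these variables, and a map $h:[n]\to[b]$. Substitute $x_i=\xi_i\,y^{(h(i))}(z_i)$ in $f$ and apply $\psi^{\otimes b}$. The result is a polynomial $\Phi(\xi,z)$ of degree $O(k\ell)$.

Non-multilinear monomials of $f$ contribute zero. Distinct multilinear monomials carry distinct monomials in $\xi$, so they cannot cancel. Thus $\Phi=0$ on no-instances. On a yes-instance, $\Phi\ne0$ whenever some multilinear monomial of $f$ puts a number of variables belonging to $\mathcal L$ in every block.

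We choose $h$ uniformly at random and test $\Phi$ at a random point, using the Schwartz–Zippel lemma. This is colour coding [AYZ] in which a colour can hold several variables.

Our sieves come from the squared Vandermonde determinant, which underlies the Hankel constructions of [Pra, BP]. Write
$$\Delta(z_1,\dots,z_\ell)^2=\prod_{i<j}(z_i-z_j)^2=\sum_\alpha c_\alpha z^\alpha.$$
Define $\varphi_\ell(y_{\alpha_1}\cdots y_{\alpha_\ell})=c_\alpha$, and let $\varphi_\ell$ vanish in all other degrees. This is well defined because $\Delta^2$ is symmetric. We have $\varphi_\ell(\prod_i y(z_i))=\Delta^2$, so $\varphi_\ell$ is a sieve for $\{\ell\}$.

The functional $\varphi_\ell$ factors through the graded algebra
$$A_\ell=\mathbb F[y]\big/\{p:\varphi_\ell(pq)=0\text{ for all }q\}.$$
The pairing $\varphi_\ell(pq)$ on $A_\ell$ is nondegenerate, so $A_\ell$ is Gorenstein. The next estimate corresponds to Pratt's bound on the partial derivatives of the Hankel determinant.

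**Lemma 7.** We have $\dim A_3\le12$ and $\dim A_\ell\le(\ell+1)(3\sqrt3/2)^\ell$.

*Proof.* The parts of degrees $j$ and $\ell-j$ have the same dimension. It is the rank of the coefficient matrix of $\Delta^2$ with $z_1,\dots,z_j$ on one side and the other variables on the other.

Each column, read as a polynomial in $z_1,\dots,z_j$, is $\Delta(z_1,\dots,z_j)^2$ times a symmetric polynomial of individual degree at most $2(\ell-j)$. So the rank is at most $\binom{2\ell-j}{j}$.

For $\ell=3$ this gives $1+5+5+1=12$. For $j\le\ell/2$,
$$\binom{2\ell-j}{j}\le 2^j(3/2)^{2\ell-j}=(9/4)^\ell(4/3)^j\le(3\sqrt3/2)^\ell.\qquad∎$$

### 5.2 Proof of part (a)

Use $\varphi_\ell$ with $b=k/\ell$. A fixed $k$-set puts exactly $\ell$ variables in each block with probability
$$\frac{k!}{(\ell!)^b\,b^k}\ge(e\sqrt\ell)^{-k/\ell}.$$
This follows from $k!\ge(k/e)^k$ and $\ell!\le e\sqrt\ell\,(\ell/e)^\ell$.

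To evaluate $\Phi$ at a point, we compute the image of $f$ in $A_\ell^{\otimes b}$. Apply Lemma 3 with a constant $m$, which gives polynomially many products. After substitution, each factor has degree at most $3k/m$ in at most $2k$ variables. There are $M=2^{O(k\log m/m)}$ monomials of such degrees. Expand each factor gate by gate in time $O^*(M^2)$.

Keep the running product as a vector in $A_\ell^{\otimes b}$. Multiplication by one variable applies a constant-size matrix to one tensor factor. Multiplication by an expanded factor therefore costs $O^*(M(\dim A_\ell)^b)$. We never have to multiply two general elements of the algebra.

Including repetitions, the running time is $O^*(c^k)$ with
$$c=\frac{3\sqrt3}{2}\cdot\big(e\sqrt\ell\,(\ell+1)\big)^{1/\ell}\cdot2^{O(\log m/m)}.$$
As the constants $\ell$ and $m$ grow, $c$ tends to $3\sqrt3/2<2.5981$. ∎

### 5.3 Proof of part (b) in characteristic other than 2 and 3

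We use blocks of capacity three and allow some to be underfull, in the spirit of [HWZ]. Define
$$\psi(p)=\varphi_3\Big(p\cdot\big(1+y(0)+y(0)y(1)+y(0)y(1)y(2)\big)\Big).$$
Its values on $y(z_1)\cdots y(z_j)$ for $j=0,1,2,3$ are
$$4,\qquad\Delta(z_1,0,1)^2,\qquad\Delta(z_1,z_2,0)^2,\qquad\Delta(z_1,z_2,z_3)^2.$$
Its value is zero for $j>3$. So $\psi$ is a sieve for $\{0,1,2,3\}$, and it factors through $A_3$.

**Theorem** (Casnati, Jelisiejew and Notari [CJN]). *Over an algebraically closed field of characteristic other than 2 and 3, every Gorenstein algebra of vector-space dimension at most 13 is smoothable.*

Apply this to $A_3$ over the algebraic closure $\Bbbk$ of the prime field, and let $d=\dim A_3\le12$. We turn the smoothing into an evaluation formula, following the known link between smoothability and border rank [BL].

Restrict the smoothing to a curve, normalize and complete it, and make a finite base change that splits the generic fibre. This gives a free $\Bbbk[[\tau]]$-algebra $\mathcal A$ of rank $d$ with
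$$\mathcal A/\tau\mathcal A\cong A_3,\qquad \mathcal A[\tau^{-1}]\cong\Bbbk((\tau))^d.$$
Lift $y_0,\dots,y_4$ to $\mathcal A$, and lift $\psi$ to a linear map $\mathcal A\to\Bbbk[[\tau]]$. The lifted map is a $\Bbbk((\tau))$-linear combination of the $d$ coordinate homomorphisms. By integrality, these homomorphisms send $\mathcal A$ into $\Bbbk[[\tau]]$.

Clearing denominators gives an integer $\kappa\ge0$, weights $w_i\in\Bbbk[[\tau]]$ and points $a_i\in\Bbbk[[\tau]]^5$ such that every polynomial $p$ satisfies
$$\sum_{i=1}^d w_i\,p(a_i)\equiv\tau^\kappa\psi(p)\pmod{\tau^{\kappa+1}}.\tag{5}$$
Truncate the weights and points modulo $\tau^{\kappa+1}$. They are now a fixed finite amount of data in a finite extension of the prime field, which we adjoin to $\mathbb F$.

Multiply $b$ copies of (5) and extend by linearity. Every polynomial $p$ in the $b$ blocks then satisfies
$$\sum_{i_1,\dots,i_b}w_{i_1}\cdots w_{i_b}\;p(a_{i_1},\dots,a_{i_b})\equiv\tau^{\kappa b}\,\psi^{\otimes b}(p)\pmod{\tau^{\kappa b+1}}.$$
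So a value of $\Phi$ takes at most $12^b$ evaluations of the circuit modulo $\tau^{\kappa b+1}$. This needs only polynomial space.

Write $k=909\nu$ and take $b=344\nu$. Consider the event that a fixed $k$-set puts exactly $j$ variables in exactly $b_j$ blocks, where
$$(b_0,b_1,b_2,b_3)=(2\nu,\,18\nu,\,81\nu,\,243\nu).$$
These numbers satisfy $\sum_j b_j=b$, $\sum_j jb_j=k$ and $b_j/b=9^j/(172\,j!)$. The event has probability
$$\frac{k!}{b^k}\cdot\frac{b!}{\prod_jb_j!}\cdot\prod_j(j!)^{-b_j}\ \ge\ (b+1)^{-4}\,172^b\Big(\frac{k}{9eb}\Big)^k.$$
Here we used $k!\ge(k/e)^k$ and the standard bound $b!/\prod_j b_j!\ge(b+1)^{-4}\prod_j(b/b_j)^{b_j}$.

Put $\beta=344/909$. Including repetitions, the running time is $O^*(c^k)$ with
$$c=9e\beta\,(12/172)^\beta=3.3800\ldots<3.39.\qquad∎$$

### 5.4 Proof of part (b) in characteristic $p\in\{2,3\}$

Here time $O^*(p^k)$ suffices. For $p=2$ this is the known determinantal sieve [EKW]. The case $p=3$ uses the same Frobenius argument; compare [Gly].

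Substitute $x_i=\xi_i\lambda_i(w)^{p-1}$, where $\lambda_i$ is a linear form in $w_1,\dots,w_k$ with indeterminate coefficients. The result is homogeneous of degree $(p-1)k$ in $w$. Its sum over $w\in\mathbb F_p^k$ is therefore $(-1)^k$ times the coefficient of $(w_1\cdots w_k)^{p-1}$.

A non-multilinear monomial becomes a multiple of some $\lambda_i^p\in(w_1^p,\dots,w_k^p)$, so it contributes zero. A multilinear monomial contributes a nonzero polynomial, as one sees by specializing its $k$ forms to $w_1,\dots,w_k$. The variables $\xi_i$ prevent cancellation between monomials.

One random evaluation takes $p^k$ circuit evaluations and polynomial space. This completes the proof of Theorem 2. ∎

## References

- **[ACDM]** V. Arvind, A. Chatterjee, R. Datta, P. Mukhopadhyay. Fast exact algorithms using Hadamard product of polynomials. arXiv, 2018.
- **[Ant]** Anthropic. Manuscript on a subexponential algorithm for 3-SAT, 2026. Cited through [Maj].
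- **[AV]** M. Agrawal, V. Vinay. Arithmetic circuits: a chasm at depth four. FOCS 2008.
- **[AW]** J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
- **[AYZ]** N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM* 42, 1995.
- **[BDH]** C. Brand, H. Dell, T. Husfeldt. Extensor-coding. STOC 2018.
- **[BKK]** A. Björklund, P. Kaski, Ł. Kowalik. Counting thin subgraphs via packings faster than meet-in-the-middle time. SODA 2014.
- **[BL]** M. Bläser, V. Lysikov. On degeneration of tensors and algebras. MFCS 2016.
- **[BP]** C. Brand, K. Pratt. An algorithmic method of partial derivatives. arXiv:2005.05143.
- **[CDM]** R. Curticapean, H. Dell, D. Marx. Homomorphisms are a good basis for counting small subgraphs. STOC 2017.
- **[CJN]** G. Casnati, J. Jelisiejew, R. Notari. Irreducibility of the Gorenstein loci of Hilbert schemes via ray families. *Algebra & Number Theory* 9, 2015.
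- **[EKW]** E. Eiben, T. Koana, M. Wahlström. Determinantal sieving. SODA 2024.
- **[ELSX]** Ajaykrishnan E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: subexponential parameterized algorithms for undirected paths and cycles. arXiv:2612.13406.
- **[Gly]** D. Glynn. The modular counterparts of Cayley's hyperdeterminants. *Bull. Austral. Math. Soc.* 57, 1998.
- **[HWZ]** F. Hüffner, S. Wernicke, T. Zichner. Algorithm engineering for color-coding with applications to signaling pathway detection. *Algorithmica* 52, 2008.
- **[Hya]** L. Hyafil. On the parallel evaluation of multivariate polynomials. *SIAM J. Comput.* 8, 1979.
- **[KK]** T. Koana, S. Kumabe. On problems exactly as hard as FPT = W[1]. arXiv:2612.10657.
- **[KW]** I. Koutis, R. Williams. Limits and applications of group algebras for parameterized problems. *ACM Trans. Algorithms* 12, 2016.
- **[Maj]** R. Majdoddin. Lowered crossover points of Anthropic's subexponential 3-SAT algorithm. arXiv:2610.41622.
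- **[Ope]** OpenAI. Manuscript on a subexponential algorithm for 3-SAT, 2026. Cited through [ELSX].
- **[Pra]** K. Pratt. Waring rank, parameterized and exact algorithms. FOCS 2019; arXiv:1807.06194.
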